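# Continuity of the Ising phase transition without reflection positivity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the spontaneous magnetization vanishes at the critical temperature for every translation-invariant, summable, irreducible Ising ferromagnet on $\mathbb Z^d$, $d\ge2$. The same holds on slabs, and on amenable groups containing $\mathbb Z^2$. The proof makes translated copies of a domain wall cross and glues them with a four-replica inequality.

## 1. Introduction

Let $V$ be countable, and let $J_{uv}=J_{vu}\ge0$ satisfy $\sum_vJ_{uv}<\infty$ for each $u$. Write $\mu^+_\beta,\mu^-_\beta,\mu^0_\beta$ for the plus, minus and free Ising states. Write $\phi^1_\beta,\phi^0_\beta$ for the wired and free FK–Ising measures. Fix $o\in V$ and put
$$m(\beta)=\mu_\beta^+(\sigma_o),\qquad \beta_c=\inf\{\beta:m(\beta)>0\}.$$
Call $J$ *irreducible* if the graph $\{uv:J_{uv}>0\}$ is connected. The transition is *continuous* if $m(\beta_c)=0$.

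### Previous results

Continuity was known in the following cases.

- The nearest-neighbour model on $\mathbb Z^2$ (Yang [Y]) and planar biperiodic graphs (Duminil-Copin–Lis [DL]).
- The nearest-neighbour model for $d\ge4$ (Aizenman–Fernández [AF]).
- Reflection-positive interactions whose random walk is transient, including the nearest-neighbour model on $\mathbb Z^3$ (Aizenman–Duminil-Copin–Sidoravicius [ADS]).
- Sufficiently spread-out models above the upper critical dimension (Sakai [S], Heydenreich–van der Hofstad–Sakai [HHS]).
- Amenable transitive graphs of exponential growth (Raoufi [R1]) and nonamenable groups (Hutchcroft [H]).

There is also a detailed critical theory for small perturbations of the planar model [GGM, O1]. The nonplanar, nonperturbative results on $\mathbb Z^d$ rest on the infrared bound. That bound requires reflection positivity, and it does not give continuity on two-dimensional slabs.

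For Bernoulli percolation, continuity was proved on slabs in [DST]. In 2026 it was proved on $\mathbb Z^d$, through the Kozma–Nitzan inequality (see [Go]), and on quasi-transitive graphs [O2]. Jiang, Lang and Sun [JLS] extended that inequality to random-cluster measures, but did not deduce continuity.

### New results

**Theorem 1.** *Let $J$ be irreducible. Then $m(\beta_c)=0$ in each of the following cases.*

*(a) $V=\mathbb Z^d$ with $d\ge2$, and $J$ is translation invariant.*

*(b) $V=\mathbb Z^d\times\{1,\dots,k\}$ with $d\ge2$, and $J$ is $\mathbb Z^d$-invariant and of finite range. This includes all slabs $\mathbb Z^2\times\{0,\dots,n\}^{j}$.*

*(c) $V$ is a finitely generated amenable group containing $\mathbb Z^2$, and $J$ is left invariant. By Gromov's theorem this includes all groups of superlinear polynomial growth.*

Part (a) answers Question Q1 of [ADS] for their whole class of interactions when $d\ge2$. The restriction on $d$ is necessary, since the transition is discontinuous for $J_{uv}=|u-v|^{-2}$ on $\mathbb Z$ [ACCN]. To my knowledge, (a) was open even for general finite-range interactions, and (b) was open for general nearest-neighbour slabs. The proof gives no critical exponent.

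Say that **(U)** holds at $\beta$ if $\phi^0_\beta=\phi^1_\beta$ and this measure has at most one infinite cluster almost surely.

**Theorem 2.** *Suppose that $\mathbb Z^2$ acts freely on $V$ and preserves $J$. If (U) holds at $\beta_*$ and $m(\beta_*)>0$, then $m(\beta)>0$ for some $\beta<\beta_*$.*

Raoufi [R2, Theorem 1 and Corollary 3] proved the following for invariant, summable, irreducible ferromagnets on amenable transitive graphs. At every $\beta$, we have $\phi^0_\beta=\phi^1_\beta$, and every invariant Gibbs state is a mixture of $\mu^\pm_\beta$. Hence
$$\phi^0_\beta(u\leftrightarrow v)=\mu^0_\beta(\sigma_u\sigma_v)=\mu^+_\beta(\sigma_u\sigma_v)=\phi^1_\beta(u\leftrightarrow v\text{ or }u,v\leftrightarrow\infty),$$
so (U) holds in cases (a) and (c). Section 8 proves (U) in case (b). Thus Theorem 2 implies Theorem 1.

### Method

Basu and Sapozhnikov [BS] proved a Russo–Seymour–Welsh theorem for percolation on slabs, building on [DST]. They use a symmetry and an auxiliary copy of the configuration to force two paths to cross in projection. They then glue the paths by a local modification of bounded cost.

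Our argument for domain walls loosely resembles this scheme, though we use none of their estimates. Local modifications of bounded cost fix the position of a wall (Lemma 7). Translated copies of the wall are made to cross, and gluing them produces a cheaper wall at a smaller scale (Lemma 9). Iterating leads to a contradiction at a fixed scale.

We use the Griffiths, FKG and GHS inequalities and the Edwards–Sokal coupling freely; see [ACCN, Gr].

## 2. Inequalities for wall free energies

In this section $\Lambda\subset V$ is finite and
$$\Psi(h)=\log\big\langle e^{\sum_v h(v)\sigma_v}\big\rangle^0_{\Lambda,\beta},\qquad h\in\mathbb R^\Lambda .$$
The function $\Psi$ is even. By FKG, all its second partial derivatives are nonnegative.

**Lemma 3.** *Let $h_1,\dots,h_4\ge0$ and $h=\sum_i h_i$. Then*
$$\Psi(h)+\sum_{j=2}^4\Psi(h-2h_1-2h_j)\le\sum_{i=1}^4\Psi(h-2h_i).$$

*Proof.* We use the change of variables of Ellis and Monroe [EM]. Take four replicas, and at each site set
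$$\begin{aligned}2a_1&=\sigma^1+\sigma^2+\sigma^3+\sigma^4,&2a_2&=\sigma^1+\sigma^2-\sigma^3-\sigma^4,\\2a_3&=\sigma^1-\sigma^2+\sigma^3-\sigma^4,&2a_4&=-\sigma^1+\sigma^2+\sigma^3-\sigma^4.\end{aligned}$$
This map is orthogonal. It sends $\{\pm1\}^4$ to the eight vectors $\pm2e_i$ and the eight sign vectors with product $+1$. So every monomial in $a_1,\dots,a_4$ has nonnegative sum over these sixteen points.

Up to normalization, the exponential of the right side of the lemma is
$$\sum_{a}\exp\Big(\beta\sum_{\{u,v\}}J_{uv}\,a(u)\cdot a(v)+2\sum_{i,v}h_i(v)a_i(v)\Big).$$
The exponential of the left side is the same expression with $h_4$ replaced by $-h_4$. Expand the exponentials and compare term by term. ∎

Define
$$H_\Lambda(f,g)=\Psi(g+f)-\Psi(g-f).$$
This is symmetric in $f$ and $g$. It is the free energy cost of reversing the field $f$ against the field $g$.

**Lemma 4.** *Let $f\ge0$.*

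- **(H1)** *$H_\Lambda(f,\cdot)$ is odd, nondecreasing and $2$-Lipschitz in $\ell^1$.*
- **(H2)** *All second partial derivatives of $H_\Lambda(f,\cdot)$ are nonpositive on $\{g\ge0\}$.*
- **(H3)** *If $k_i\ge0$ and $\sum_i k_i\le g$, then*
$$\sum_i\big[H_\Lambda(f,g)-H_\Lambda(f,g-2k_i)\big]\le2H_\Lambda(f,g).$$

*Proof.* The derivative in $g(v)$ is the difference between the magnetizations at $v$ in the fields $g+f$ and $g-f$. It lies in $[0,2]$ by FKG, which gives (H1).

Put $d(k)=H_\Lambda(f,g)-H_\Lambda(f,g-2k)$, which is nonnegative for $k\ge0$. For $k,k'\ge0$ with $k+k'\le g$, apply Lemma 3 to $(f,k,k',g-k-k')$. It states that
$$d(k)+d(k')\le d(k+k').$$
Since $d(g)=2H_\Lambda(f,g)$, this gives (H3). Letting $k,k'\to0$ gives (H2) for $g>0$, and hence for $g\ge0$ by continuity. ∎

The next lemma glues crossing walls. Let $G$ be a finitely additive map from an algebra of subsets of a set $\Omega$ to $[0,\infty)^\Lambda$. Define the *cut function*
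$$F(S)=H_\Lambda\big(G(S),G(\Omega\setminus S)\big)=\Psi(G(\Omega))-\Psi\big(G(\Omega)-2G(S)\big).$$

**Lemma 5 (gluing).** *The function $F$ is nonnegative, submodular and invariant under complementation, and $F(\emptyset)=0$. For any two finite partitions $(P_i)$ and $(Q_j)$ of $\Omega$,*
$$\sum_{i,j}F(P_i\cap Q_j)\le\sum_iF(P_i)+\sum_jF(Q_j).\tag{1}$$

*Proof.* The first assertions follow from (H1), symmetry and the sign of the second derivatives of $\Psi$.

For disjoint sets put $I(S,S')=F(S)+F(S')-F(S\cup S')$. By submodularity, $I$ is nondecreasing in each argument. Lemma 3, applied to the fields of three disjoint sets and of the complement of their union, gives
$$I(S,S'\cup S'')\ge I(S,S')+I(S,S'').$$
(For minimal cuts this is the monogamy inequality of Hayden, Headrick and Maloney [HHM].) With $P_{<i}=\bigcup_{l<i}P_l$, we obtain
$$I(P_{<i},P_i)\ge\sum_jI(P_{<i},P_i\cap Q_j)\ge\sum_jI(P_{<i}\cap Q_j,P_i\cap Q_j).$$
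Sum over $i$. The left side telescopes to $\sum_iF(P_i)$, and the right side to $\sum_{i,j}F(P_i\cap Q_j)-\sum_jF(Q_j)$. ∎

## 3. A background state

Sections 3–7 prove Theorem 2 by contradiction. Assume that (U) holds at $\beta_*$, that $m:=m(\beta_*)>0$, and that $m(\beta)=0$ for all $\beta<\beta_*$. Write $\mu^+=\mu^+_{\beta_*}$ and $\phi=\phi^0_{\beta_*}=\phi^1_{\beta_*}$. Identify the orbit of $o$ with $\mathbb Z^2$, and write $\tau_x$ for the shifts.

Let $\mathbb P_{\beta,\lambda}$ be the infinite-volume limit of the free measures tilted by $e^{\lambda\sum_v\sigma_v}$, where $\lambda>0$. It is $\mathbb Z^2$-invariant. The magnetization $\mathbb E_{\beta,\lambda}\sigma_o$ is nondecreasing and concave in $\lambda$, and tends to $1$ as $\lambda\to\infty$. For $\beta<\beta_*$ it tends to $0$ as $\lambda\downarrow0$, by comparison with finite-volume plus states.

Fix $\zeta\in(0,1/4)$, to be specified in Section 4. For each $\beta<\beta_*$ we can choose $\lambda=\lambda(\beta)>0$ such that
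$$\mathbb E_{\beta,\lambda}\sigma_o=(1-2\zeta)m.\tag{2}$$

We have $\lambda(\beta)\to0$ as $\beta\uparrow\beta_*$. Indeed, the Edwards–Sokal coupling and FKG give
$$\mathbb E_{\beta,\lambda}\sigma_o\ge\phi^0_{\Lambda,\beta}\big[\tanh(\lambda|\mathcal C_o|)\big],$$
where $\mathcal C_o$ is the cluster of $o$. For fixed $\lambda>0$, let $\beta\uparrow\beta_*$ and then $\Lambda\uparrow V$. The limit of the right side is at least $\phi(o\leftrightarrow\infty)=m$.

Write $\mathbb P=\mathbb P_{\beta,\lambda(\beta)}$. For finitely supported $h:\mathbb Z^2\to\mathbb R$, let $\mathbb E_h$ denote expectation under $\mathbb P$ tilted by $e^{\sum_v h(v)\sigma_v}$. The next lemma says that, under a weak field of arbitrary signs, the system looks like $\mu^+$ up to sign near most points.

**Lemma 6.** *Let $q$ be a local function with $q(\sigma)=q(-\sigma)$, and let $\eta>0$. There exist $\kappa>0$ and $\beta_1<\beta_*$ such that*
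$$\Big|\sum_x\nu(x)\,\mathbb E_h[q\circ\tau_x]-\mu^+(q)\Big|\le\eta$$
*whenever $\beta_1<\beta<\beta_*$, $\nu$ is a finitely supported probability on $\mathbb Z^2$, and $\|\nu\|_\infty\|h\|_1\le\kappa$.*

*Proof.* Take sequences with $\beta_n\to\beta_*$ from below and $\|\nu_n\|_\infty\|h_n\|_1\to0$. We must show that the sum converges to $\mu^+(q)$. We may replace $\mathbb P$ by its version in a sufficiently large finite volume, depending on $n$.

Given $\sigma$, form $\omega$ by opening each pair $uv$ with $\sigma_u=\sigma_v$ independently with probability $1-e^{-2\beta_nJ_{uv}}$. Consider the tilted law of $(\sigma,\omega)$, shifted by an independent $x\sim\nu_n$. Let $\mathbf Q$ be a subsequential weak limit of these laws.

*Step 1: under $\mathbf Q$, the law of $\omega$ is $\phi$.* Let $E$ be an increasing cylinder event and let $\xi>0$. Without the tilt, $\omega$ is the restriction of a random-cluster configuration with a ghost vertex.

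Let $\Lambda'$ be a large finite set. Condition on the edges with no endpoint in $\Lambda'+x$. The conditional probability of the translated event $E_x$ lies between the free and wired probabilities of $E$ in $\Lambda'$. By (U) and $\lambda(\beta_n)\to0$, we can fix $\Lambda'$ so that both are within $\xi$ of $\phi(E)$ for large $n$.

Choose $\ell$ so that the translates of $\Lambda'$ by $\ell\mathbb Z^2$ are disjoint. Put $Z=\sum_x\nu_n(x)1_{E_x}-\phi(E)$. Apply the Azuma–Hoeffding bound on each coset of $\ell\mathbb Z^2$, and Hölder's inequality across the cosets. This gives
$$\log\mathbb E\,e^{y(\pm Z-\xi)}\le y^2\ell^2\|\nu_n\|_\infty/8\qquad(y>0).$$
The tilt has density at most $e^{2\|h_n\|_1}$. By Jensen's inequality,
$$\pm\mathbb E_{h_n}Z-\xi\le\inf_{y>0}\Big(\frac{2\|h_n\|_1}y+\frac{y\ell^2\|\nu_n\|_\infty}8\Big)=\ell\sqrt{\|h_n\|_1\|\nu_n\|_\infty}\to0.$$
Hence $\mathbf Q(E)=\phi(E)$.

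*Step 2: the spins.* Fix a finite $S\subset V$. On the event that $S+x$ is a cluster, flipping its spins changes the logarithm of the weight by at most
$$2\lambda(\beta_n)|S|+2\sum_{v\in S}|h_n(v+x)|.$$
The $\nu_n$-average of this bound tends to zero. The event that $S$ is a cluster is approximated by cylinder events uniformly in $n$, because $uv$ is open with probability at most $2\beta_*J_{uv}$. So $\mathbf Q$ is invariant under flipping $S$ on that event.

Spins are constant on clusters, and there is exactly one infinite cluster. Call its spin $\varsigma$. Given $\omega$ and $\varsigma$, the finite clusters carry independent uniform signs. Therefore $\varsigma\sigma$ has law $\mu^+$, and $\mathbf Q(q)=\mu^+(q)$. ∎

## 4. Constants and block spins

Let $D_r\subset\mathbb R^2$ be the closed disc of radius $r$ about $0$. For subsets of $\mathbb R^2$, $|\cdot|$ denotes area. Fix a smooth probability density $\chi\le1$ supported in $D_1$. Fix $C\ge1$ bounding the norms of the gradient and Hessian of $\chi*1_A$ for all Borel sets $A$. Put
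$$M=810C,\qquad\alpha=\frac1{10M},\qquad W=D_{M+2},\qquad C_1=\frac{2C}{\alpha^2},\qquad r=\frac1{20CC_1^2}.$$
Choose $s\in(0,r/20]$ with $267s/r^2\le\sqrt{s/C}$, and set $K=C^2/s^2$. These are all absolute constants. Next define, in order,
$$\theta=\frac m{20},\qquad\varepsilon=\frac{\theta}{20K|W|},\qquad t=\frac{23}{\varepsilon^3},\qquad\zeta=\frac{e^{-2t}}{8t^2},$$
$$T_0=\max\Big\{\frac4{\varepsilon^2},\ \frac{2+\log(2/(m\zeta))}\theta\Big\},\qquad\eta=\frac{m\zeta e^{-2T_0}}{16T_0}.$$

For $x\in\mathbb R^2$, let $X_x$ be the average of $\sigma$ over $\lfloor x\rfloor+\{0,\dots,b-1\}^2$. The state $\mu^+$ is tail trivial, hence ergodic under $\mathbb Z^2$. So we can fix $b\ge16/\varepsilon$ with $\mu^+(|X_0-m|)\le\eta$.

Take $\kappa$ from Lemma 6 for $q=\big||X_0|-m\big|$, and put $a_0=2KT_0/\kappa$.

From now on, a *field* is a finite signed measure $h$ on $\mathbb R^2$ with bounded support. Its total variation is $\|h\|$, and functions are regarded as densities. Let $\mathbb E_h$ denote the tilt by $e^{\int X\,dh}$. By (2) and Lemma 6, we can **fix $\beta<\beta_*$** so close to $\beta_*$ that the following hold.

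- **(A)** If $U$ is a bounded Borel set and $\|h\|\le\kappa|U|$, then $\int_U\mathbb E_h\big||X_x|-m\big|\,dx\le2\eta|U|$.
- **(B)** $\mathbb E|X_x-X_y|\le3\eta$ whenever $|x-y|\le4\sqrt{a_0}$.
- **(C)** $\mathbb EX_x=(1-2\zeta)m\ge m/2$, and $\operatorname{Var}_h(X_x)\le e^{-2t}/t^2$ for every $h\ge0$.

For (A), let $\nu$ be the law of $\lfloor x\rfloor$ for $x$ uniform in $U$, so that $\|\nu\|_\infty\le1/|U|$. For (B), apply Lemma 6 with $h=0$ to finitely many functions. For (C), note that (A) with $h=0$ gives $\operatorname{Var}X_x\le4\eta+4\zeta\le8\zeta$. By GHS, adding a nonnegative field does not increase this variance.

Define
$$\psi(h)=\log\mathbb E\,e^{\int X\,dh},\qquad H(f,g)=\psi(g+f)-\psi(g-f).$$
If $\hat f,\hat g$ are the induced fields on the spins, then
$$H(f,g)=\lim_{\Lambda\uparrow V} H_\Lambda(\hat f,\hat g+\lambda1_\Lambda).$$
Thus monotonicity, the Lipschitz bound, (H2) and (H3) hold in each of the two variables. Also $0\le H(f,g)\le2\|f\|$ for $f,g\ge0$.

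Let $\bar H(f,g)$ be the average of $H$ over simultaneous translations of $f$ and $g$ by $v\in[0,1]^2$. Then $\bar H$ is invariant under all translations of $\mathbb R^2$. Since $|X_{x+v}-X_x|\le4/b$,
$$|\bar H(f,g)-H(f,g)|\le\tfrac\varepsilon2(\|f\|+\|g\|).\tag{3}$$

## 5. Fixing the position of a wall

**Lemma 7.** *Let $f,g\ge0$ be fields, let $W'$ be a bounded Borel set, and let $w>0$. Suppose that*
$$\|f\|+\|g\|+w|W'|\le N\qquad\text{and}\qquad 4/\varepsilon^2\le N\le\kappa|W'|.$$
*Then there is a Borel set $A\subset W'$ with*
$$\bar H(f+w1_A,\ g+w1_{W'\setminus A})\le\bar H(f,g)+10\varepsilon N.$$

*Proof.* We distribute $w1_{W'}$ between the two arguments of $H$ in rounds. Denote the current arguments again by $f,g$, and let $U\subset W'$ be the unassigned set.

**Claim.** If $w|U|>\varepsilon N$, there is $U'\subset U$ with $|U'|\ge|U|/4$ such that adding $w1_{U'}$ to one of the two arguments increases $H$ by at most $7\varepsilon w|U'|$.

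Given the claim, finitely many rounds lead to $w|U|\le\varepsilon N$, at total cost at most $7\varepsilon N$. Assigning the remainder arbitrarily costs at most $2\varepsilon N$. Two applications of (3) cost at most $\varepsilon N$. So it remains to prove the claim.

*Step 1: a single pin has bounded cost.* Write $\mathbb E_\pm=\mathbb E_{g\pm f}$. Since $|U|>\varepsilon|W'|$, property (A) and Markov's inequality show that, for $y$ in at least half of $U$,
$$\mathbb E_+\big||X_y|-m\big|+\mathbb E_-\big||X_y|-m\big|\le\frac{8\eta}\varepsilon\le\frac{e^{-t}}{6t}.$$
For such $y$ we have $\mathbb E_+e^{tX_y}\le2e^{tm}$ and $\mathbb P_-\big(|X_y|\ge m-\tfrac1{2t}\big)\ge2/3$. Hence there are a sign $\varsigma$ and a set $U'$ of such points, with $|U'|\ge|U|/4$, on which
$$\mathbb E_-e^{\varsigma tX_y}\ge\tfrac13e^{tm-1/2}.$$

Put $\Gamma(k)=H(f,g+k)$ if $\varsigma=1$, and $\Gamma(k)=H(f+k,g)$ if $\varsigma=-1$. For $y\in U'$,
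$$\Gamma(t\delta_y)-\Gamma(0)=\log\mathbb E_+e^{tX_y}-\log\mathbb E_-e^{\varsigma tX_y}\le\log6+\tfrac12<3.$$

*Step 2: many pins.* Let $n=\lceil\varepsilon w|U'|\rceil$, so that $\varepsilon^2N/4\le n\le2\varepsilon w|U'|$. Take independent uniform points $y_1,\dots,y_n\in U'$, and write $\mathbf E$ for expectation over them. Set $k_j=t\sum_{i\le j}\delta_{y_i}$. By (H2),
$$\Gamma(k_j)\le\Gamma(0)+3j.\tag{4}$$
By (H3), exchangeability and $\Gamma(0)\le2N$,
$$\mathbf E\big[\Gamma(k_n)-\Gamma(k_n-2t\delta_{y_n})\big]\le\frac{2(2N+3n)}n\le\frac{22}{\varepsilon^2}.\tag{5}$$

*Step 3: the remaining response is small.* Let $\mathbb E'_\pm$ be defined like $\mathbb E_\pm$ after adding $k_{n-1}$ to the chosen argument. The derivative of $\Gamma$ at $k_{n-1}$ in direction $\delta_y$ is
$$\partial(y)=\mathbb E'_+X_y-\varsigma\,\mathbb E'_-X_y.$$
By monotonicity, the bracket in (5), with $y=y_n$, is at least
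$$\begin{aligned}\Gamma(k_{n-1})-\Gamma(k_{n-1}-t\delta_y)&=\log\mathbb E'_-e^{-\varsigma tX_y}-\log\mathbb E'_+e^{-tX_y}\\&\ge t\,\partial(y)-t^2e^{2t}\operatorname{Var}'_+(X_y)\\&\ge t\,\partial(y)-1.\end{aligned}$$
We used Jensen's inequality for the first logarithm, $e^z\le1+z+z^2e^{|z|}$ for the second, and then (C). Consequently $\mathbf E\,\partial(y_n)\le23/(\varepsilon^2t)=\varepsilon$.

Finally, monotonicity, (H2) and (4) give
$$\Gamma(w1_{U'})\le\mathbf E\,\Gamma(k_{n-1}+w1_{U'})\le\Gamma(0)+3n+w|U'|\,\mathbf E\,\partial(y_n)\le\Gamma(0)+7\varepsilon w|U'|.\qquad∎$$

## 6. Crossing and gluing walls

Since $J$ need not have any rotational symmetry, we allow arbitrary linear coordinates. A *frame* is a matrix $L\in GL_2(\mathbb R)$. Put
$$|L|=|\det L|,\qquad T_L=T_0(|L|/a_0)^{1/4},\qquad H_L(f,g)=\bar H(L_*f,L_*g),$$
where $L_*$ is the push-forward of measures. The functional $H_L$ is translation invariant and monotone. Let $R=D_5\setminus D_3$. We make three definitions.

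- $L$ is **loose** if $H_L(T_L\chi,0)\le\theta T_L$.
- $L$ **carries a droplet** if $H_L(T_L\chi,T_L1_R)\le\theta T_L$.
- A Borel set $A\subset W$ is a **cheap cut** for $L$ if $H_L(KT_L1_A,KT_L1_{W\setminus A})\le2\theta T_L$. Its **profile** is $\rho=\chi*1_A$.

When $L$ is understood, write $T=T_L$. For a bounded Borel set $U$ and Borel $S\subset U$, put
$$F_U(S)=H_L(KT1_S,KT1_{U\setminus S}).$$
Extend $F_U$ to subsets of $\Omega=U\sqcup\{\infty\}$ by invariance under complementation. Then $F_U$ is an average of limits of cut functions, in which the point $\infty$ carries the field $\lambda1_\Lambda$. So it satisfies the conclusions of Lemma 5.

**Lemma 8.** *Let $\rho$ be the profile of a cheap cut $A$, and suppose that $p+U\subset D_{M+1}$. Then*
$$\int_0^1F_U\big(\{x\in U:\rho(p+x)>u\}\big)\,du\le2\theta T.$$

*Proof.* This is the convexity of the Lovász extension [L]. For $y\in D_1$ let $A_y=\{x\in U:p+x-y\in A\}$. Translation invariance and monotonicity give $F_U(A_y)\le2\theta T$.

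Sample $y_1,\dots,y_n$ independently from $\chi$, and let $\rho_n=\frac1n\sum_i1_{A_{y_i}}$. Repeatedly replacing two sets by their union and intersection sorts the $A_{y_i}$ into the chain $\{\rho_n\ge j/n\}$, $1\le j\le n$. By submodularity,
$$\int_0^1F_U(\{\rho_n>u\})\,du\le2\theta T.$$
Almost surely $\rho_n\to\rho(p+\cdot)$ in $L^1(U)$. Since $|F_U(S)-F_U(S')|\le4KT|S\triangle S'|$, we may pass to the limit. ∎

Call a profile $\rho$ **two-dimensional** if $\max_{D_M}|e\cdot\nabla\rho|\ge\alpha$ for every unit vector $e$.

**Lemma 9.** *Suppose that $L$ has a cheap cut with a two-dimensional profile $\rho$. Then some frame $L'$ with $|L|/K\le|L'|\le|L|/2$ carries a droplet.*

*Proof.* *Step 1: two translates cross.* Choose $p\in D_M$ with $|\nabla\rho(p)|\ge\alpha$. Take a unit vector $e\perp\nabla\rho(p)$, and choose $p'\in D_M$ with $|e\cdot\nabla\rho(p')|\ge\alpha$. The matrix $B$ with rows $\nabla\rho(p)$ and $\nabla\rho(p')$ satisfies
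$$\alpha^2\le|\det B|\le C^2,\qquad\|B^{-1}\|\le C_1.$$
Let $U=B^{-1}D_r\subset D_1$, and set $\rho_1=\rho(p+\cdot)$ and $\rho_2=\rho(p'+\cdot)$ on $U$. Define
$$\Phi(y)=\big(\rho_1(B^{-1}y),\rho_2(B^{-1}y)\big),\qquad y\in D_r.$$
Then $\|D\Phi-\mathrm{Id}\|\le2CC_1^2r=1/10$ on $D_r$. So $\Phi$ changes distances by a factor in $[0.9,1.1]$. By the contraction principle, $\Phi(D_{r/2})$ contains $\Phi(0)+D_{0.4r}$.

*Step 2: gluing.* Set $\rho_i(\infty)=0$. By Lemma 8 and averaging over the offset, for $i=1,2$ there is a progression $u_{i,j}=u_{i,0}+3sj$ such that
$$\sum_{j\in\mathbb Z}F_U(\{\rho_i>u_{i,j}\})\le\frac{2\theta T}{3s}.$$
Levels outside $[0,1)$ give the sets $\Omega$ or $\emptyset$, and contribute zero.

For each $i$, the strips $\{u_{i,j}<\rho_i\le u_{i,j+1}\}$ partition $\Omega$. Each strip is the intersection of one level set with the complement of the next. Its cost is therefore at most the sum of their costs. Call the intersection of a strip of $\rho_1$ with a strip of $\rho_2$ a *cell*. By (1),
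$$\sum_{\text{cells }S}F_U(S)\le\frac{8\theta T}{3s}.$$

Cells correspond to the squares of a grid of mesh $3s$. Since $s\le r/20$, at least $(r/(10s))^2+1$ of these squares have their centre in $\Phi(0)+D_{0.4r}$. At most one of the corresponding cells contains $\infty$. So one of the others, $S\subset U$, satisfies
$$F_U(S)\le267\,\theta Ts/r^2\le\theta T\sqrt{s/C}.\tag{6}$$

*Step 3: the new frame.* Write the centre of the square of $S$ as $\Phi(y_0)$, with $y_0\in D_{r/2}$. The distortion bound gives
$$y_0+D_s\subset BS\subset y_0+D_{3s},\qquad y_0+D_{5s}\subset BU.$$
Put $L'=sLB^{-1}$ and $\gamma=|L'|/|L|=s^2/|\det B|$. Then $1/K\le\gamma\le s^2/\alpha^2\le1/2$, and
$$T\sqrt{s/C}\le T_{L'}\le T.$$

Use the coordinate $z$ defined by $x=B^{-1}(y_0+sz)$. In this coordinate, $S$ contains $D_1$ and $U\setminus S$ contains $R$. The measure $KT\,dx$ has density $K\gamma T\ge T_{L'}$. Translation invariance, monotonicity and (6) now give
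$$H_{L'}(T_{L'}\chi,T_{L'}1_R)\le F_U(S)\le\theta T_{L'}.\qquad∎$$

**Lemma 10.** *Let $|L|\ge a_0$. If $L$ is loose, it has a cheap cut whose profile satisfies $\rho(0)\ge0.9$. If $L$ carries a droplet, it has a cheap cut with a two-dimensional profile.*

*Proof.* Let $g=0$ in the first case and $g=T1_R$ in the second. Apply Lemma 7 to the push-forwards of $T\chi$, $g$ and $KT1_W$, with $N=2KT|W|$. Its hypotheses hold because $T\ge4/\varepsilon^2$ and $2KT\le\kappa|L|$. Since $10\varepsilon N=\theta T$, we obtain $A\subset W$ with
$$H_L(T\chi+KT1_A,\ g+KT1_{W\setminus A})\le2\theta T.\tag{7}$$
In particular, $A$ is a cheap cut.

Suppose that a field $k\ge0$ lies below both arguments in (7). By monotonicity, Jensen's inequality and (C),
$$2\theta T\ge H_L(k,k)\ge m\|k\|,$$
so $\|k\|\le T/10$. Taking $k=T\chi1_{W\setminus A}$ gives $\int_A\chi\ge0.9$. We may and do take $\chi$ even, so this says $\rho(0)\ge0.9$.

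In the second case, taking $k=T1_{R\cap A}$ also gives $|R\cap A|\le0.1$. Hence $\rho(4e)\le0.1$ for every unit vector $e$. So $|e\cdot\nabla\rho|\ge0.2\ge\alpha$ somewhere on the segment from $0$ to $4e$. ∎

## 7. Proof of Theorem 2

**Step 1. No frame with $|L|\ge a_0/K$ carries a droplet.**

Suppose that one does. By repeated use of Lemmas 10 and 9, we may assume $a_0/K\le|L|<a_0$. Then $K^{-1/4}T_0\le T\le T_0$.

Choose a unit vector $e$ with $|Le|\le\sqrt{a_0}$, and put $v=4Le$. Let $\pi$ be any translate of $L_*\chi$, and let $\pi'$ be the translate of $\pi$ by $v$. By Jensen's inequality and (C),
$$\psi(T\pi'+T\pi)\ge mT.$$
By convexity and (B),
$$\psi(T\pi'-T\pi)\le\log\sup_x\mathbb E\,e^{T(X_{x+v}-X_x)}\le3\eta Te^{2T}\le1.$$
Since $1_R\ge\chi(\cdot-4e)$ and $T\ge K^{-1/4}T_0>2/m$, we get
$$H_L(T\chi,T1_R)\ge mT-1>\theta T.$$
This is a contradiction.

**Step 2. If $L$ is loose and $|L|\ge a_0$, there is a loose frame $L'$ with $|L'|=81|L|$.**

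Take the cheap cut from Lemma 10, with $\rho(0)\ge0.9$. By Step 1 and Lemma 9, its profile is not two-dimensional. So there is a unit vector $e$ with $|e\cdot\nabla\rho|<\alpha$ on $D_M$.

Let $B$ be the linear map that multiplies $e$ by $M$ and $e^\perp$ by $1/(10C)$. Its determinant is $81$. On the ellipse $U=BD_1\subset D_M$,
$$\rho\ge0.9-C\cdot\frac1{10C}-\alpha M=0.7.$$
Lemma 8 therefore gives
$$H_L(KT1_U,0)=F_U(U)\le2\theta T/0.7\le3\theta T.$$
For $L'=LB$ we have $T_{L'}=3T$. Hence
$$H_{L'}(T_{L'}\chi,0)\le H_{L'}(81KT1_{D_1},0)=F_U(U)\le\theta T_{L'}.$$

**Step 3. The frame $L_0=\sqrt{a_0}\,\mathrm{Id}$ is loose.**

Let $\pi$ be any translate of $(L_0)_*\chi$, and let $Y=\int X\,d\pi\in[-1,1]$. By (A) and (B), $\mathbb E\big||Y|-m\big|\le5\eta$. Since $\mathbb EY=(1-2\zeta)m$,
$$\mathbb P(Y<0)\ge\tfrac12(\mathbb E|Y|-\mathbb EY)\ge m\zeta-3\eta.$$
By Markov's inequality,
$$\mathbb P(Y\le-m+1/T_0)\ge m\zeta-3\eta-5\eta T_0\ge m\zeta/2.$$
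It follows that
$$\psi(-T_0\pi)\ge T_0m-1+\log(m\zeta/2).$$
On the other hand,
$$\psi(T_0\pi)\le\log\big(e^{T_0m}+5\eta T_0e^{T_0}\big)\le T_0m+1.$$
Therefore $H_{L_0}(T_0\chi,0)\le2+\log(2/(m\zeta))\le\theta T_0$.

**Step 4. Frames of large determinant are not loose.**

Let $f$ be any translate of $T_LL_*\chi$. The induced spin field $\hat f$ is at most $T_L/|L|$ at every site. For large $|L|$ this is smaller than the fixed background field $\lambda>0$.

Then $\lambda-u\hat f\ge0$ for all $u\in[0,1]$. All magnetizations along this path of fields are nonnegative, so $\psi(-f)\le0$. Also $\psi(f)\ge mT_L/2$, by Jensen's inequality and (C). Hence
$$H_L(T_L\chi,0)\ge mT_L/2>\theta T_L.$$

Steps 2 and 3 produce loose frames of arbitrarily large determinant, contradicting Step 4. This proves Theorem 2. ∎

## 8. Property (U) on periodic graphs

Raoufi's theorem is stated for transitive graphs, and slabs are generally not transitive. We therefore prove (U) in case (b). The idea of studying bridges in a two-ended double-current cluster is from [R2].

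Fix $\beta$ and an edge $e_0$ with $J_0:=J_{e_0}>0$. For $e=uv$ write $\sigma_e=\sigma_u\sigma_v$. It suffices to show that
$$\Delta:=\beta J_0\big(\mu^+_\beta(\sigma_{e_0})-\mu^0_\beta(\sigma_{e_0})\big)$$
vanishes. Then the ordered measures $\phi^0_\beta\le\phi^1_\beta$ have the same edge marginals, so they coincide. The infinite cluster is unique by the Burton–Keane argument [BK].

Let $\mathcal E$ be the set of translates of $e_0$ by a cube of side $\ell$ in $\mathbb Z^d$. A bar denotes the average over $e\in\mathcal E$. Below, $o(1)$ tends to zero as first $\Lambda\uparrow V$ and then $\ell\to\infty$, uniformly over endpoints $x,y$ of edges of $\mathcal E$.

Both FK measures are ergodic. In the Edwards–Sokal coupling, the conditional expectation of $\omega_e$ given $\sigma$ is a nonconstant affine function of $\sigma_e$. Hence $\bar\sigma$ has variance $o(1)$ under both $\langle\cdot\rangle^+_\Lambda$ and $\langle\cdot\rangle_\Lambda^0$.

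**Bridges have density $\Delta$.** Let $\mathbf P^A$ be the law of two independent random currents on $\Lambda$, both with source set $A$ in $\Lambda$: a current $n_1$ with plus boundary condition and a current $n_2$ with free boundary condition (see [ADS]). Let $\mathcal M$ be the multigraph of $n_1+n_2$ with the edges to the ghost vertex removed. Given $n_1+n_2$, the current $n_2$ is a uniform sub-multigraph of $\mathcal M$ whose odd-degree vertices are $A$.

Let $b_e$ indicate that $e$ is a *bridge*: it has multiplicity one and lies on no cycle of $\mathcal M$. Let $s_e^{xy}$ indicate that $e$ is a bridge on a self-avoiding path from $x$ to $y$ in $\mathcal M$. Put $\xi_e=n_1(e)-n_2(e)$. Every edge of $\mathcal M$ on a cycle belongs to $n_2$ with conditional probability $1/2$. Thus
$$\mathbf E^\emptyset[\xi_e\mid n_1+n_2]=b_e,\qquad\mathbf E^{\{x,y\}}[\xi_e\mid n_1+n_2]=b_e-2s^{xy}_e.\tag{8}$$

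For a sourceless current and distinct $e,e'\in\mathcal E$, the means of $n(e)$ and $n(e)n(e')$ are $\beta J_0\langle\sigma_e\rangle$ and $(\beta J_0)^2\langle\sigma_e\sigma_{e'}\rangle$. The second moment of $n(e)$ is bounded. Hence $\bar\xi=\Delta+o(1)$ in $L^2(\mathbf P^\emptyset)$. By (8), the same holds for $\bar b$.

**Few bridges separate two given points.** By the switching lemma, the law of $n_1+n_2$ under $\mathbf P^{\{x,y\}}$ is its law under $\mathbf P^\emptyset$ conditioned on $x\leftrightarrow y$ in $\mathcal M$. This event has probability $c=\langle\sigma_x\sigma_y\rangle^+_\Lambda\langle\sigma_x\sigma_y\rangle^0_\Lambda$. Directly from the current expansion,
$$c\,\mathbf E^{\{x,y\}}\bar\xi=\beta J_0\Big(\langle\sigma_x\sigma_y\bar\sigma\rangle^+_\Lambda\langle\sigma_x\sigma_y\rangle^0_\Lambda-\langle\sigma_x\sigma_y\rangle^+_\Lambda\langle\sigma_x\sigma_y\bar\sigma\rangle^0_\Lambda\Big)=c\Delta+o(1).$$
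By (8), the same quantity equals
$$\mathbf E^\emptyset[\bar b\,;\,x\leftrightarrow y]-2\mathbf E^\emptyset\bar s^{xy}=c\Delta+o(1)-2\mathbf E^\emptyset\bar s^{xy}.$$
Therefore
$$\mathbf E^\emptyset\bar s^{xy}=o(1).\tag{9}$$

**Bridges are linearly ordered.** The factorial moments of the currents are given by even spin correlations. So, as $\Lambda\uparrow V$, the law of $\mathcal M$ under $\mathbf P^\emptyset$ converges to a $\mathbb Z^d$-invariant limit. The limit is insertion tolerant, since current values are independent given their parities. By the Burton–Keane argument, it has at most one infinite cluster, and that cluster has at most two ends.

Consider three edges, each of which splits this cluster into two infinite parts. One of them separates the other two, since otherwise there would be three ends.

In finite volume, a bridge $e$ has $n_1(e)=1$. It lies on a cycle of $n_1$, which must pass through the ghost. So both sides of $e$ reach the boundary of $\Lambda$.

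Fix three distinct edges of $\mathcal E$ and one endpoint of each. By local convergence, the following holds outside an event whose probability tends to zero as $\Lambda\uparrow V$: if all three are bridges, then one lies on a self-avoiding path between the chosen endpoints of the other two. Averaging over triples and using (9),
$$\Delta^3=\mathbf E^\emptyset[\bar b^{\,3}]+o(1)\le3\max_{x\ne y}\mathbf E^\emptyset\bar s^{xy}+o(1)=o(1).$$
Thus $\Delta=0$. This proves (U) in case (b) and completes the proof of Theorem 1. ∎
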